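\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\gep}{\epsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{Compact simple Lie groups and property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Kazhdan group is a discrete group with property (T). By work of Margulis and Sullivan, each compact connected simple Lie group of rank at least two contains a dense Kazhdan subgroup, which depends on the Lie group. We ask whether this dependence can be removed, and prove that:
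(a) a single finitely presented Kazhdan group has a dense image in every compact connected simple Lie group of rank at least two;
(b) a compact connected group with polynomially many simple quotients contains a dense Kazhdan subgroup if and only if it maps neither onto the circle nor onto $SO(3)$;
(c) for large $N$, an explicit group of unitary $N\times N$ matrices over the group ring of $\Gamma$ is Kazhdan if and only if $\Gamma$ is.
Statement (a) is the counterpart for compact Lie groups of a theorem of Ershov, Jaikin-Zapirain and Kassabov on finite simple groups of Lie type.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be a discrete group and $H$ a compact group. A homomorphism $\Lambda\to H$ is \emph{dense} if its image is dense, and $\Lambda$ is a \emph{Kazhdan group} if it has property (T) (see Section~\ref{s:prelim}). By a \emph{simple Lie group} we always mean a compact connected Lie group with simple Lie algebra. In the basic cases it is known whether $H$ receives a dense homomorphism from a Kazhdan group:
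\begin{enumerate}
\item the circle does not, since Abelian Kazhdan groups are finite;
\item $SO(3)$ does not (Zimmer \cite{Z});
\item every simple Lie group of rank at least two does (Margulis \cite{M}, \cite[Chapter III]{Mbook}; independently Sullivan \cite{Su} for $SO(n)$, $n\ge5$).
\end{enumerate}
The groups in (3), which solved the Banach--Ruziewicz problem for spheres of dimension at least four, are arithmetic lattices, and they change with $H$.

Outside Lie groups, the main general fact is an obstruction. Ferrer, Hern\'andez and Uspenskij \cite[Proposition 5.5]{FHU} argue as follows. If a group has too many irreducible representations, the pigeonhole principle gives two of them, $\rho_1$ and $\rho_2$, that almost agree on a prescribed compact set. The identity operator is then almost invariant under the \emph{two-sided action}
\begin{equation}\label{e:two}
T\longmapsto\rho_1(g)\,T\,\rho_2(g)^{-1},
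\end{equation}
which has no non-zero invariant vector. In this way they recover Wang's theorem \cite{Wang} that the Bohr compactification of a Kazhdan group is metrizable. They do not consider how large it can be, and this leads to our question: \emph{is there one Kazhdan group that serves in (3) for all simple Lie groups of rank at least two?} For instance, does $\prod_{n\ge3}SU(n)$ contain a dense Kazhdan subgroup? To our knowledge this has remained open.

For finite groups the corresponding problem was solved in two stages. Kassabov, Lubotzky and Nikolov \cite{KLN} showed that the non-Abelian finite simple groups other than the Suzuki groups have generating sets of bounded size with a uniform spectral gap. Ershov, Jaikin-Zapirain and Kassabov \cite{EJK} then found one Kazhdan group that maps onto all finite simple groups of Lie type of rank at least two. For compact Lie groups, the first stage was recently reached by Anshu, Balasubramanian, Haferkamp, Harrow and Tan \cite[Corollary 2.18]{ABHHT}. Building on Baer and Haah \cite{BH}, they found subsets of $SU(n)$ of bounded size with a spectral gap independent of $n$. Such a gap concerns the continuous representations of $SU(n)$ only, and does not give property (T) for the discrete group that the subset generates. The method of \cite{EJK} does not apply either, since it rests on unipotent root subgroups.

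We carry out the second stage.

\medskip
{\bf Theorem~\ref{t:main}}. {\em There is a finitely presented Kazhdan group that has a dense homomorphism into every simple Lie group of rank at least two.}
\medskip

By (2), the restriction on the rank is necessary. Apart from the values of the constants, the theorem contains the result of \cite{ABHHT} quoted above for $n\ge3$.

For a compact connected group $H$, let $m_H(d)$ be the number of closed normal subgroups whose quotient is a centre-free simple Lie group of dimension at most $d$.

\medskip
{\bf Theorem~\ref{t:compact}}. {\em Let $H$ be a compact connected group. If $H$ has a dense Kazhdan subgroup, then $H$ maps neither onto the circle nor onto $SO(3)$, and $m_H$ grows at most exponentially. If $H$ has neither of these quotients and $m_H$ grows at most polynomially, then $H$ has a dense Kazhdan subgroup.}
\medskip

The new assertion is the second one. The first is the argument of \cite{FHU} made quantitative, as in \cite{Was,HRV}. We do not close the gap between the two growth conditions (Question~\ref{q:1}).

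Both theorems rest on groups in which the actions \eqref{e:two}, which also appear in \cite{FHU}, account for every failure of property (T). Let $E_N(\Gamma)$ be the group of $N\times N$ matrices over the group ring $\R\Gamma$ generated by the diagonal matrices with entries in $\Gamma$, the signed permutation matrices, and the rotation by $\pi/4$ of the first two coordinates.

\medskip
{\bf Theorem~\ref{t:ring}}. {\em Let $N\ge2^{60}$. The group $E_N(\Gamma)$ is Kazhdan if and only if $\Gamma$ is Kazhdan.}
\medskip

This takes the place of the theorem of Ershov and Jaikin-Zapirain \cite{EJ} on elementary matrices. The gain is that every unitary representation of $\Gamma$ gives a unitary representation of $E_N(\Gamma)$.

Several techniques are borrowed. Section~\ref{s:rot} expands the square of a Laplacian in the manner of Kaluba, Kielak and Nowak \cite{KKN}, and it uses Clifford groups, which also appear in \cite{BH,ABHHT}. Section~\ref{s:dim} uses polynomial transvections, as do Caprace and Kassabov \cite{CK}. The device of a spare matrix generator, which produces many inequivalent representations, is Kassabov's (see \cite{P}).

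\section{Preliminaries: invariant vectors and property (T)}\label{s:prelim}

When a unitary representation of a discrete group $G$ on a Hilbert space $\cH$ is given, we write $g\xi$ for the action. For a subgroup $X$, we write $\cH^X$ for the space of $X$-invariant vectors and $P_X$ for the orthogonal projection onto it. The group $G$ has \emph{property (T)} if there are a finite set $F\subseteq G$ and $\gep>0$ such that
\[
\gep\norm{\xi-P_G\xi}\le\max_{g\in F}\norm{g\xi-\xi}
\]
for all unitary representations and all $\xi$. We then call $(F,\gep)$ a \emph{Kazhdan pair}.

The following facts are standard (see \cite[Chapter 1]{BHV}). Property (T) passes to quotients, to extensions, and to subgroups and overgroups of finite index. The commutator subgroup of a Kazhdan group has finite index. The group $SL_3(\Z)\ltimes\Z^3$ is Kazhdan. One always has $\norm{\xi-P_G\xi}\le\sup_{g\in G}\norm{g\xi-\xi}$, so a group that is a product $X_1\cdots X_r$ of Kazhdan subgroups is Kazhdan. We also need two deeper results.

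\begin{fact}[{\cite[Theorem 6.7]{Sh}}]\label{f:shalom}
Every Kazhdan group is a quotient of a finitely presented Kazhdan group.
\end{fact}

\begin{fact}[{\cite[Theorem 1.2]{EJ}}]\label{f:ej}
Let $G$ be generated by finite subgroups $X_1,\dots,X_r$, and let $\gep<1/(r-1)$. Suppose that, for $i\ne j$, the inequality $\norm{P_{X_i}P_{X_j}-P_{\langle X_i,X_j\rangle}}\le\gep$ holds in every unitary representation of $\langle X_i,X_j\rangle$. Then $G$ is Kazhdan.
\end{fact}

For two subgroups we use the following familiar variant.

\begin{lem}\label{l:angle}
Let $G$ be generated by subgroups $X$ and $Y$. Suppose that in every unitary representation of $G$
\[
\norm{(1-P_X)P_Y\xi}\le\tfrac12\norm{\xi-P_Y\xi}\qquad(\xi\in\cH^X).
\]
Then $\norm{\xi-P_G\xi}\le3\norm{\xi-P_X\xi}+2\norm{\xi-P_Y\xi}$ for all $\xi\in\cH$. In particular, $G$ is Kazhdan if $X$ and $Y$ are.
\end{lem}

\begin{proof}
Put $\delta(\xi)=\norm{\xi-P_Y\xi}$. For $\xi\in\cH^X$, the vector $\xi'=P_XP_Y\xi$ satisfies $\norm{\xi'-\xi}\le\delta(\xi)$ and $\delta(\xi')\le\norm{\xi'-P_Y\xi}\le\delta(\xi)/2$. Iteration gives a $G$-invariant limit within $2\delta(\xi)$ of $\xi$. For a general $\xi$, apply this to $P_X\xi$.
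\end{proof}

Let $\K$ be $\R$, $\C$ or the quaternions $\mathbb H$. We write $U_n(\K)$ for $O(n)$, $U(n)$, $Sp(n)$ and $S_n(\K)$ for $SO(n)$, $SU(n)$, $Sp(n)$, respectively. A representation $\rho:\Gamma\to U_D(\K)$ is \emph{full} if $\rho(\Gamma)$ spans $M_D(\K)$ over $\R$. The outer tensor product of a full real representation and a full representation is full.

\section{Groups generated by plane rotations}\label{s:rot}

In this section we treat $K_N=E_N(\{1\})$. Let $B_N\subseteq O(N)$ be the group of signed permutation matrices, and put
\[
h=\frac1{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix},\qquad L=\langle B_2,h\rangle .
\]
Thus $L$ is the symmetry group of a regular octagon. For a pair $e=\{i,j\}$, let $L_e$ be the copy of $L$ acting on the coordinates $i,j$. These finite groups generate $K_N$, they are permuted under conjugation by $B_N$, and they commute when the pairs are disjoint. In a unitary representation of $K_N$, put
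\[
Q_e=1-P_{L_e},\qquad \Delta=\sum_eQ_e .
\]

If $\xi$ is $B_N$-invariant, then $(Q_e\xi,Q_f\xi)$ depends only on $i=|e\cap f|$, and we denote it by $a_i$. These numbers are real, and $|a_1|\le a_2$. For disjoint pairs, $a_0=\norm{Q_eQ_f\xi}^2\ge0$. For every set $I$ of $m\ge4$ coordinates,
\begin{equation}\label{e:square}
\Bigl\Vert\sum_{e\subseteq I}Q_e\xi\Bigr\Vert^2=\binom m2\Bigl(a_2+2(m-2)a_1+\binom{m-2}2a_0\Bigr).
\end{equation}

We shall bound $a_1$ from below with the help of a finite subgroup. Let $m=2^r\le N$, and identify the first $m$ coordinates with $\F_2^r$, so that $\R^m=(\R^2)^{\otimes r}$. Let $h_j$ be the operator $h$ on the $j$th tensor factor. Let $\cC_0\subseteq B_m$ be generated by the affine permutations of $\F_2^r$ and the diagonal matrices $(-1)^{f(x)}$ with $\deg f\le2$. The \emph{real Clifford group} $\cC=\langle\cC_0,h_1,\dots,h_r\rangle$ is finite. It has a normal extraspecial $2$-subgroup, contained in $\cC_0$, with quotient $O^+_{2r}(2)$ \cite[Section 2]{NRS}.

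In this quotient $\cC_0$ becomes the stabilizer of a maximal totally singular subspace $U$, and $h_1\cdots h_j$ moves $U$ to a subspace that meets $U$ in codimension $j$. Witt's theorem therefore gives the Bruhat decomposition
\begin{equation}\label{e:bruhat}
\cC=\bigcup_{j=0}^r\cC_0\,h_1\cdots h_j\,\cC_0 .
\end{equation}

\begin{lem}\label{l:local}
Let $m=2^{14}\le N$. For every $B_N$-invariant vector, $a_1+2m^4a_0\ge a_2/m$.
\end{lem}

\begin{proof}
Put $r=14$. Since $|a_1|\le a_2$, we may assume that $a_2>0$ and $a_0\le a_2/m^4$.

Let $\mathcal M_j$ be the partition of $\F_2^r$ into pairs that differ in the $j$th digit only. Then $h_j\in\prod_{e\in\mathcal M_j}L_e$, so $\cC\subseteq K_N$. The squared distance from $\xi$ to the invariant vectors of this product is at most $\sum_{e\in\mathcal M_j}\norm{Q_e\xi}^2=ma_2/2$. Hence $\norm{h_j\xi-\xi}\le\sqrt{2ma_2}$. By \eqref{e:bruhat}, the vector $v=\xi-P_{\cC}\xi$ satisfies
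\[
\norm v\le r\sqrt{2ma_2}.
\]

Take $e\in\mathcal M_1$ and consider the projection
\[
R=Q_e\prod_{f\in\mathcal M_1\setminus\{e\}}(1-Q_f).
\]
The diagonal subgroup $L\otimes1$ of $\prod_{f\in\mathcal M_1}L_f$ lies in $\cC$ and commutes with $R$. On the range of $R$ it acts as $L_e$ does, so it has no non-zero invariant vector there. Consequently $RP_{\cC}=0$ and $(v,R\xi)=\norm{R\xi}^2$. Moreover,
\[
a_2-\norm{R\xi}^2=\norm{Q_e\xi-R\xi}^2\le\sum_{f\in\mathcal M_1\setminus\{e\}}\norm{Q_eQ_f\xi}^2\le ma_0 .
\]
It follows that
\[
\operatorname{Re}(v,Q_e\xi)\ge a_2-ma_0-\norm v\sqrt{ma_0}\ge a_2\Bigl(1-\frac1{m^3}-\frac{\sqrt2\,r}m\Bigr)\ge\frac{a_2}2 .
\]

The affine group fixes $\xi$ and $v$ and is transitive on pairs, so this inequality holds for every pair $e\subseteq\F_2^r$. Sum over these pairs and apply the Cauchy--Schwarz inequality and \eqref{e:square}. We get
\[
\frac{m-1}{16r^2}\,a_2\le a_2+2(m-2)a_1+\binom{m-2}2a_0\le2a_2+2(m-2)a_1 .
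\]
The coefficient on the left exceeds $5$, whence $a_1\ge a_2/m$.
\end{proof}

\begin{prop}\label{p:gap}
Let $N\ge2^{60}$. For every vector $\xi$ in a unitary representation of $K_N$,
\[
\norm{\xi-P_{K_N}\xi}^2\le\frac{2^{14}}N\sum_e\norm{Q_e\xi}^2 .
\]
In particular, $K_N$ is Kazhdan.
\end{prop}

\begin{proof}
Put $m=2^{14}$. The kernel of $\Delta$ is $\cH^{K_N}$, so we must show that $\Delta$ has no spectrum in $(0,N/m)$. Let $Z$ be the group of diagonal matrices in $B_N$. Since $\Delta$ commutes with $B_N$, it preserves $\cH^{B_N}$, $\cH^Z\ominus\cH^{B_N}$ and $\cH\ominus\cH^Z$.

Let $\xi\in\cH^{B_N}$. As $(N-3)/4\ge2m^4$, formula \eqref{e:square} for all $N$ coordinates and Lemma~\ref{l:local} give
\[
\norm{\Delta\xi}^2\ge\binom N2\,2(N-2)\frac{a_2}m\ge\frac Nm(\Delta\xi,\xi).
\]
This settles the first subspace.

The second has no non-zero vector fixed by all permutations. In a non-trivial irreducible representation of the symmetric group, the sum of the transpositions $\tau_e$ is a scalar at most $\binom N2-N$ (see \cite{DS}). Hence $\Delta\ge\sum_e(1-\tau_e)/2\ge N/2$ on the second subspace.

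Finally, a non-trivial character of $Z$ is non-trivial on $Z\cap L_e$ for at least $N-1$ pairs $e$. So $\Delta\ge\sum_e(1-P_{Z\cap L_e})\ge N-1$ on the third.
\end{proof}

\section{Unitary matrices over group rings}\label{s:ring}

The group $E_N(\Gamma)$ is generated by $K_N$ and the diagonal group $\Gamma^N$. We denote the $i$th factor of $\Gamma^N$ by $\Gamma^{(i)}$. A unitary representation $\rho$ of $\Gamma$ on $W$, applied entry by entry, gives a unitary representation $\rho_N$ of $E_N(\Gamma)$ on $W^N$.

\begin{thm}\label{t:ring}
Let $N\ge2^{60}$. The group $E_N(\Gamma)$ is Kazhdan if and only if $\Gamma$ is Kazhdan.
\end{thm}

Here is how the two implications are related. If $\Gamma$ is not Kazhdan, a two-sided action has almost invariant vectors. Each of these is a sum of components on which just one factor $\Gamma^{(i)}$ acts non-trivially. In an arbitrary representation, we sort the components of a $K_N$-invariant vector by the number of factors that act non-trivially. Components with one such factor can be removed without loss of invariance under a given $L_e$, because $\diag(\gamma,\gamma)$ commutes with $L$. The error left by the other components is small enough for Proposition~\ref{p:gap}.

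\begin{proof}
Suppose that $\Gamma$ is not Kazhdan. Take a representation $\rho$ on $W$ with almost invariant vectors and no non-zero invariant vector. Let $1$ be the trivial representation of $\Gamma$, and let $E_N(\Gamma)$ act on the Hilbert--Schmidt operators $\C^N\to W^N$ by $T\mapsto\rho_N(g)\,T\,1_N(g)^{-1}$. The range of an invariant operator consists of $\Gamma^N$-invariant vectors, so it is zero. For $w\in W$, the operator $I_N\otimes w$ is fixed by $K_N$, and $\gamma\in\Gamma^{(i)}$ moves it by $\norm{\rho(\gamma)w-w}$. Thus this action has almost invariant vectors, and $E_N(\Gamma)$ is not Kazhdan.

For the converse we check the hypothesis of Lemma~\ref{l:angle} with $X=K_N$ and $Y=\Gamma^N$. Let $P_i=P_{\Gamma^{(i)}}$ and $P=P_1\cdots P_N=P_Y$, and let $\xi$ be $K_N$-invariant.

For $e=\{i,j\}$, let $D_e$ be the projection onto the vectors fixed by the diagonal subgroup of $\Gamma^{(i)}\times\Gamma^{(j)}$. It commutes with every $P_l$, because $\Gamma^{(l)}$ is normal in $\Gamma^N$. Also $D_eP_i=D_eP_j=P_iP_j$. Hence
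\[
D_e=P_iP_j+D_e(1-P_i)(1-P_j).
\]
Put $\xi_e=(1-P_i)(1-P_j)\prod_{l\notin e}P_l\,\xi$. The group $L_e$ commutes with $D_e$ and with $P_l$ for $l\notin e$. Therefore the vector
\[
D_e\prod_{l\notin e}P_l\,\xi=P\xi+D_e\xi_e
\]
is $L_e$-invariant, and $\norm{Q_eP\xi}\le\norm{\xi_e}$.

The vectors $\xi_e$ are the images of $\xi-P\xi$ under pairwise orthogonal projections. So Proposition~\ref{p:gap} gives
\[
\norm{(1-P_{K_N})P\xi}^2\le2^{-46}\sum_e\norm{\xi_e}^2\le2^{-46}\norm{\xi-P\xi}^2 .
\]
By Lemma~\ref{l:angle}, every vector $\zeta$ satisfies
\begin{equation}\label{e:EN}
\norm{\zeta-P_{E_N(\Gamma)}\zeta}\le3\norm{\zeta-P_{K_N}\zeta}+2\norm{\zeta-P\zeta},
\end{equation}
and $E_N(\Gamma)$ is Kazhdan if $\Gamma$ is.
\end{proof}

The dimension of $\rho_N$ is a multiple of $N$. To reach other dimensions, we attach further coordinates that carry only subspaces of $W$. Let $\fix(\rho,T)$ denote the dimension over $\K$ of the space fixed by $T$. A \emph{counting form} on $\Gamma$ is a function of finite-dimensional representations of the shape
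\[
\nu(\rho)=\sum_{j=1}^s\varepsilon_j\fix(\rho,T_j),
\]
where $s\ge1$, $\varepsilon_j=\pm1$, and the $T_j$ are finite elementary Abelian $2$-subgroups of $\Gamma$, possibly trivial or repeated. Counting forms are closed under sums and differences. Given counting forms $\nu$ on $\Gamma$ and $\nu'$ on $\Gamma'$, there is one on $\Gamma\times\Gamma'$ whose value at $\rho\otimes\rho'$ is $\nu(\rho)\nu'(\rho')$ for all real $\rho$ and $\rho'$.

\begin{prop}\label{p:extend}
Let $\nu$ be a counting form on a Kazhdan group $\Gamma$. There are a Kazhdan group $G\supseteq\Gamma$ and an integer $N'\ge1$ with the following property. For every full representation $\rho:\Gamma\to U_D(\K)$ there is a homomorphism
\[
\pi_\rho:G\to U_n(\K),\qquad n=N'D+\nu(\rho)>D,
\]
such that $\pi_\rho(\gamma)=\rho(\gamma)\oplus I$ for $\gamma\in\Gamma$ and $\pi_\rho([G,G])$ is a dense subgroup of $S_n(\K)$.
\end{prop}

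\begin{proof}
Put $N=2^{60}s^2$ and $E=E_N(\Gamma)$. Let $p_j\in\R\Gamma$ be the average of the elements of $T_j$ if $\varepsilon_j=1$, and $1$ minus this average if $\varepsilon_j=-1$.

\emph{Step 1.} For a self-adjoint idempotent $p\in\R\Gamma$ and a permutation matrix $\sigma$, put $\sigma[p]=I+(\sigma-I)\otimes p$. Call $p$ \emph{admissible} if $\sigma[p]\in E$ for all $\sigma\in\Alt(N)$. We claim that each $p_j$ is admissible.

If $t\in\Gamma$ and $t^2=1$, then $h\diag(1,t)h=\tau[(1-t)/2]$, where $\tau$ is the transposition. So $(1-t)/2$ is admissible. If $p$ is admissible, so is $1-p$, because $\sigma[1-p]=\sigma\cdot\sigma[p]^{-1}$. If $p$ and $p'$ commute, the commutator of $\sigma[p]$ and $\sigma'[p']$ is $\sigma''[pp']$, where $\sigma''$ is the commutator of $\sigma$ and $\sigma'$. Since $\Alt(N)$ is perfect, a product of commuting admissible idempotents is admissible. The claim follows.

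\emph{Step 2.} Let $p=\diag(1,\dots,1,p_1,\dots,p_s)$, a matrix of size $N+s$. We regard $E$ as a group of unitaries in the algebra $pM_{N+s}(\R\Gamma)p$, acting on the first $N$ coordinates. Split these coordinates into sets $I_1,\dots,I_s$ of equal size. The finite group
\[
A=\prod_{j=1}^s\Alt(I_j\cup\{N+j\})
\]
maps into the same unitary group, an element $\sigma$ of the $j$th factor going to $p+(\sigma-I)\otimes p_j$. Let $G$ be generated by $E$ and the image of $A$, and identify $\Gamma$ with $\Gamma^{(1)}$.

A representation $\rho$ on $W=\K^D$ gives a representation $\pi_\rho$ of $G$ on
\begin{equation}\label{e:sum}
W^N\oplus\rho(p_1)W\oplus\dots\oplus\rho(p_s)W .
\end{equation}
Its dimension is $N'D+\nu(\rho)$, where $N'$ is $N$ plus the number of negative $\varepsilon_j$.

\emph{Step 3.} We prove that $G$ is Kazhdan by applying Lemma~\ref{l:angle} to $E$ and the image of $A$. Let $\xi$ be $E$-invariant, and put $\zeta=P_A\xi$ and $\delta=\norm{\xi-\zeta}$.

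By Step 1, the elements of $A$ that fix $N+1,\dots,N+s$ fix $\xi$. So for $a\in A$ the vector $a\xi$ depends only on $x=(a(N+1),\dots,a(N+s))$, and we denote it by $\xi_x$. Then $\zeta$ is the average of the $\xi_x$, and $\norm{\xi_x-\xi}\le2\delta$.

Let $J\subseteq\{1,\dots,N\}$ have at most two elements. If no entry of $x$ lies in $J$, we can choose $a$ to be a product of $3$-cycles that avoid $J$. Then $a$ commutes with every element of $E$ supported on $J$, and these elements fix $\xi_x$. The proportion of the remaining $x$ is at most $|J|s/N$. Hence
\[
\norm{Q_e\zeta}\le\frac{4s\delta}N,\qquad\norm{(1-P_i)\zeta}\le\frac{2s\delta}N
\]
for all pairs $e$ and all $i$. Proposition~\ref{p:gap} gives $\norm{\zeta-P_{K_N}\zeta}^2\le2^{-43}\delta^2$, and
\[
\norm{\zeta-P\zeta}^2\le\sum_i\norm{(1-P_i)\zeta}^2\le2^{-58}\delta^2 .
\]
By \eqref{e:EN}, $\norm{\zeta-P_E\zeta}\le\delta/2$, as required.

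\emph{Step 4.} Let $\rho$ be full, and let $\mathfrak g$ be the Lie algebra of the closure of $\pi_\rho(G)$. A proper closed subgroup of $SO(3)$ with an element of order $8$ preserves a line. Two rotations by $\pi/4$ about different axes preserve no common line, so they generate a dense subgroup. Hence the closure of $K_N$ contains $SO(N)$.

Conjugation by $\Gamma^N$ now shows that, for $2\le l\le N$, the algebra $\mathfrak g$ contains
\[
X_l(b)=E_{1l}\otimes b-E_{l1}\otimes b^*
\]
for all $b\in\rho(\Gamma)$, where the $E_{ij}$ are matrix units. By fullness this holds for all $b\in M_D(\K)$. Take $l\in I_j\setminus\{1\}$ and $b$ with $b=b\rho(p_j)$. Conjugate $X_l(b)$ by a $3$-cycle in $A$ that fixes $1$ and sends $l$ to $N+j$. This gives the corresponding operators between the first summand of \eqref{e:sum} and $\rho(p_j)W$.

Thus $\mathfrak g$ contains the space $\mathfrak p$ of all skew-adjoint operators that are off-diagonal with respect to the first summand and its orthogonal complement. As in every symmetric decomposition, $\mathfrak p+[\mathfrak p,\mathfrak p]$ is an ideal of the Lie algebra of $S_n(\K)$, and that algebra is simple. So the closure of $\pi_\rho(G)$ contains $S_n(\K)$. The last assertion follows, since $S_n(\K)$ is perfect and contains all commutators of $U_n(\K)$.
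\end{proof}

\section{Representations of prescribed dimension}\label{s:dim}

We next show that the dimensions in Proposition~\ref{p:extend} can cover all large integers.

\begin{prop}\label{p:dim}
There are a Kazhdan group $\Gamma$, a counting form $\nu$ on $\Gamma$ and $c>0$ with the following property. For every integer $N'\ge1$ and all sufficiently large $n$, there are at least $\exp(c\log^2n)$ full real representations $\rho$ of $\Gamma$, with pairwise distinct kernels, such that $N'\dim\rho+\nu(\rho)=n$.
\end{prop}

The two-sided action shows where the difficulty lies. Irreducible representations of a Kazhdan group on $\C^n$ and $\C^{n+1}$ cannot almost agree on a Kazhdan set, for the inclusion $\C^n\to\C^{n+1}$ would then be almost invariant under \eqref{e:two}. So the representation must change substantially whenever a digit of $n$ changes. We store the digits in representations of two auxiliary groups.

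\begin{lem}\label{l:heis}
There is a Kazhdan group $\Gamma_1$ with full real representations $\sigma_d$, $d\ge2$, of dimension $16d^3$, and with counting forms $\nu_0,\dots,\nu_3$ such that $\nu_j(\sigma_d)=d^j$ for all $d$.
\end{lem}

\begin{proof}
Let $\Gamma_1$ be the group of transformations
\[
(t,x)\longmapsto(\pm t+u\cdot x+z,\ gx+v)
\]
of $\Z\times\Z^3$, where $g\in GL_3(\Z)$, $u,v\in\Z^3$ and $z\in\Z$. Consider the subgroup of index four with sign $+$ and $\det g=1$. The conditions $u=0$, $z=0$ and the conditions $v=0$, $z=0$ define two copies of $SL_3(\Z)\ltimes\Z^3$ in it. Each of its elements is a product of at most six elements of these copies, since a translation of $t$ is a commutator. Hence $\Gamma_1$ is Kazhdan.

Reduce $t$ and $x$ modulo $2d$. Let $\sigma_d$ be the representation on the real functions $\operatorname{Re}(f(x)e^{\pi it/d})$, where $f:(\Z/2d)^3\to\C$. In terms of $f$, its image contains multiplication by a non-real scalar, multiplication by the characters, the translations and complex conjugation. These generate the algebra of all real-linear operators, so $\sigma_d$ is full.

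The involutions $y\mapsto1-y$ and $y\mapsto-y$ of $\Z/2d$ have $d$ and $d+1$ orbits, respectively. Let $T_j$ be generated by $t\mapsto-t$, by $x_i\mapsto1-x_i$ for $i\le j$, and by $x_i\mapsto-x_i$ for $i>j$. Then $\fix(\sigma_d,T_j)=d^j(d+1)^{3-j}$. Expanding $d^j=d^j((d+1)-d)^{3-j}$ gives $\nu_j$.
\end{proof}

For the second group, put $q=32$ and fix $w\ge4$. A \emph{datum} $\omega$ consists of a space $V=\F_q^k$, $k\ge1$, and polynomial maps $\varphi_1,\dots,\varphi_w:V\to V$ of degree at most two that vanish at $0$. We require that $\varphi_1$ is the identity, that $\varphi_2,\varphi_3$ are linear generators of the algebra $\End V$, chosen once for each $k$, and that $\varphi_4$ is linear. Let $z(\varphi)$ denote the number of zeros of $\varphi$ in $V$.

\begin{lem}\label{l:poly}
There is a Kazhdan group $\Gamma_0$ with a full real representation $\rho_\omega$ of dimension $q^{3k}-1$ for each datum $\omega$, such that:
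\begin{enumerate}
\item[(i)] there are counting forms, independent of $\omega$, whose values at $\rho_\omega$ are $1$ and $q^{2k}z(\varphi_l)$, $1\le l\le w$;
\item[(ii)] two data that differ only in $\varphi_4$ give representations with distinct kernels.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the real functions on $V^3\setminus\{0\}$. For $i=1,2,3$, let $X_i=\F_q^w$ act on them through the substitutions
\[
x_i\longmapsto x_i+\sum_l\lambda_l\varphi_l(x_{i+1})\qquad(\lambda\in\F_q^w),
\]
with indices modulo $3$. Let $\psi:\F_q\to\{\pm1\}$ be a non-trivial additive character, and let $\ell$ be the first coordinate on $V$. Let $\lambda\in X_0=\F_q$ act as multiplication by $\psi(\lambda\ell(x_1))$. Define $\Gamma_0$ as the group that $X_0,\dots,X_3$ generate on the direct sum of these spaces over all data, and $\rho_\omega$ as its action on the summand of $\omega$.

The group $X_0$ commutes with $X_2$ and $X_3$. Let $(X,Y)$ be one of the other pairs $(X_0,X_1)$, $(X_1,X_2)$, $(X_2,X_3)$, $(X_3,X_1)$. An element of $X$ is described by a function $f$, which is either added to one variable or inserted in $\psi$. Conjugation by $y\in Y$ replaces $f$ by a function $f^y$ that is polynomial of degree at most two in $y$. In the case $X=X_i$ with $i\ge1$, the function $f^y$ does not involve $x_i$. So in all cases the conjugates $X^y$ generate an Abelian group $A$. It is a quotient of the finite $\F_q$-space spanned by the $f^y$, taken for all data at once.

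A non-trivial character of $A$ has the form $\psi\circ\theta$, where $\theta$ is a non-zero linear functional on this space. It is trivial on $X^y$ only if $\theta(f^y)=0$ for all $f\in X$. For some $f$, the function $y\mapsto\theta(f^y)$ is a non-zero polynomial of degree at most two, so it vanishes on a proportion at most $2/q$ of $Y$. Hence
\[
\norm{P_XP_Y-P_{\langle X,Y\rangle}}^2=\Bigl\Vert P_Y\Bigl(\frac1{|Y|}\sum_{y\in Y}P_{X^y}-P_A\Bigr)P_Y\Bigr\Vert\le\frac2q=\frac1{16}.
\]
Since $1/4<1/3$, Fact~\ref{f:ej} shows that $\Gamma_0$ is Kazhdan.

By the commutator rule for elementary matrices, the substitutions that involve only $\varphi_1,\varphi_2,\varphi_3$ generate all the maps $x_i\mapsto x_i+bx_j$ with $i\ne j$ and $b\in\End V$. So they generate $SL(V^3)$, which is transitive on $V^3\setminus\{0\}$. The conjugates of $X_0$ give multiplication by all characters of $V^3$, and these span the diagonal operators. Thus $\rho_\omega$ is full.

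Choose $t_0\ne0$ in $X_0$, and let $t_l$ be the $l$th basis vector of $X_1$. Both act as involutions, and
\[
2\fix(\rho_\omega,\langle t_0\rangle)=q^{3k}-2,\qquad
2\fix(\rho_\omega,\langle t_l\rangle)=q^{3k}+q^{2k}z(\varphi_l)-2 .
\]
Together with $\dim\rho_\omega=q^{3k}-1$, this gives (i). For (ii), write $\rho_\omega(t_4)=\rho_\omega(\gamma)$, where $\gamma$ is a word in the substitutions that involve only $\varphi_1,\varphi_2,\varphi_3$. Then $t_4\gamma^{-1}$ lies in the kernel of $\rho_\omega$, and it leaves the kernel when $\varphi_4$ is changed.
\end{proof}

\begin{lem}\label{l:carry}
Let $u\ge1$, $B=q^u$ and $k=30u$. For $1\le a\le B$ and $1\le i\le20$ there is a map $\varphi:\F_q^k\to\F_q^k$ of degree at most two with $\varphi(0)=0$ and $z(\varphi)=aB^i$.
\end{lem}

\begin{proof}
Write $a-1=\sum_{j<5u}a_j2^j$ in binary. Take $10u$ variables $y_0,\dots,y_{5u-1}$, $c_1,\dots,c_{5u}$, put $c_0=1$, and impose the $10u+1$ equations
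\[
y_j^2=y_j,\qquad c_{j+1}=a_jy_j+a_jc_j+y_jc_j\quad(0\le j<5u),\qquad c_{5u}=1 .
\]
They say that the $y_j$ are the binary digits of an integer $y\in[0,B)$, that the $c_j$ are the carries in the addition $y+(a-1)+1$, and that $y+a\ge B$. So there are exactly $a$ solutions. Of the other $20u$ variables, leave $iu$ free and set the rest equal to zero. We now have at most $k$ equations, with $aB^i$ solutions. Translate one solution to the origin.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:dim}]
Take $w=4+250\cdot40$ and $\Gamma=\Gamma_0\times\Gamma_1^{83}$. With $B$ and $k$ as in Lemma~\ref{l:carry}, we use the full representations
\[
\rho=\rho_\omega\otimes\sigma_{d_0}\otimes\dots\otimes\sigma_{d_{82}},\qquad d_{61}=\dots=d_{81}=B .
\]
Let $\Pi_l$, $0\le l\le249$, be the product of the first $l$ terms of the sequence
\[
d_0,d_0,d_0,\ d_1,d_1,d_1,\ \dots,\ d_{82},d_{82},d_{82}.
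\]
Then $\dim\rho=16^{83}(B^{90}-1)\Pi_{249}$.

By Lemma~\ref{l:heis}, each monomial of degree at most three in every $d_i$ is the value of a fixed counting form on $\Gamma_1^{83}$. This applies to the $\Pi_l$, and to $d_iB^i$ for $i\le60$. By Lemmas~\ref{l:poly} and \ref{l:carry}, a difference $q^{2k}z(\varphi_l)-q^{2k}z(\varphi_{l'})$, with distinct $l,l'\ge5$, can be given any value $(a-1)B^{60+i}$ with $1\le a\le B$ and $1\le i\le20$. So a fixed counting form involving forty of the maps can be given any value $B^{61}y$ with $0\le y<B^{20}$.

Taking sums of products, we obtain one counting form $\nu$ on $\Gamma$ such that
\[
\nu(\rho)=\sum_{i=0}^{60}d_iB^i+B^{61}\sum_{l=0}^{249}y_l\Pi_l ,
\]
where the integers $y_l\in[0,B^{20})$ can be prescribed freely by the choice of $\varphi_5,\dots,\varphi_w$.

Fix $N'$ and let $n$ be large. The constants implied by $\asymp$ below depend only on $N'$. Choose $B=q^u$ with $B^{381}\le n<(qB)^{381}$. Choose $d_0,\dots,d_{60}\in[B,2B)$, one after another, so that $R=\sum_{i\le60}d_iB^i$ is congruent to $n$ modulo $B^{61}$. Note that $R<4B^{61}$.

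Put $d=d_{82}$. Then $N'\dim\rho=Md^3$, where $M\asymp B^{336}$ does not depend on $d$ and is divisible by $B^{61}$. Let $d$ be the largest integer with $Md^3\le n-R$, so that $d\asymp B^{15}$. We have $n-R-Md^3=B^{61}Y$ for an integer $Y$, and
\[
0\le Y<\frac{7Md^2}{B^{61}}\le\frac{7\cdot16^{83}N'B^{29}}{d}\,\Pi_{249}<B^{20}\,\Pi_{249}.
\]
All the $d_i$ are less than $B^{20}$. So the mixed radix expansion $Y=\sum_ly_l\Pi_l$ has all its digits, including the leading one, in $[0,B^{20})$. With these digits, $N'\dim\rho+\nu(\rho)=n$.

The map $\varphi_4$ has not been used. Its $q^{k^2}$ values give distinct kernels, and $k=30u$ is at least an absolute positive constant times $\log n$.
\end{proof}

\section{Compact connected groups}

Call two dense homomorphisms $\alpha,\beta$ from $\Lambda$ to simple Lie groups \emph{equivalent} if the representations $\Ad\circ\alpha$ and $\Ad\circ\beta$ on the complexified Lie algebras are equivalent. These representations are irreducible. Let $\mu_\Lambda(S)$ be the number of classes of dense homomorphisms $\Lambda\to S$. We prove the main theorem in the following sharper form.

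\begin{thm}\label{t:main}
There is a finitely presented Kazhdan group $\Lambda$ that has a dense homomorphism into every simple Lie group of rank at least two. Moreover, there is $c>0$ such that $\mu_\Lambda(S)\ge\exp(c\log^2\dim S)$ for all but finitely many $S$.
\end{thm}

\begin{proof}
It is enough to treat simply connected $S$. Take $\Gamma$ and $\nu$ from Proposition~\ref{p:dim}. Let $\Phi$ be the product of $\{\pm1,\pm i\}$ and the quaternion group of order eight. It has a full representation on $\K^1$ for each of the three choices of $\K$. We tensor the representations of $\Gamma$ with these, and apply Proposition~\ref{p:extend} to $\Gamma\times\Phi$ and $\nu$. We obtain a Kazhdan group $G$ whose commutator subgroup $G'$, again Kazhdan, has dense homomorphisms $\pi_\rho$ into $SO(n)$, $SU(n)$ and $Sp(n)$ for all large $n$.

Fix $n$ and $\K$, and let $\rho,\rho'$ be two of the representations given by Proposition~\ref{p:dim}. We may assume that some $\gamma$ lies in $\ker\rho\setminus\ker\rho'$. Then $\pi_{\rho'}(\gamma)$ is not a scalar, so it does not centralize $S_n(\K)$. Its commutators with the elements of $S_n(\K)$ form a connected set that contains the identity and another point. Hence they are not all central. By density, there is $g\in G'$ for which $\pi_{\rho'}([\gamma,g])$ is not central, while $\pi_\rho([\gamma,g])=I$. Thus the two homomorphisms of $G'$ are inequivalent.

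We now pass to the spin groups. By Fact~\ref{f:shalom}, $G'$ is a quotient of a Kazhdan group $\mathcal F/\mathcal R$, where $\mathcal F$ is free of finite rank and $\mathcal R$ is the normal closure of a finite set. The group $\widetilde G=\mathcal F/\mathcal R^2[\mathcal F,\mathcal R]$ is an extension of $\mathcal F/\mathcal R$ by a finite central subgroup, so it is Kazhdan. Given a dense homomorphism $\mathcal F/\mathcal R\to SO(n)$, lift the images of the free generators to $Spin(n)$. Then $\mathcal R$ goes into the central kernel of order two, so the lift factors through $\widetilde G$. The closure of its image has full dimension and is therefore $Spin(n)$.

So $\widetilde G$ has the required homomorphisms into $SU(n)$, $Spin(n)$ and $Sp(n)$ for all large $n$. Only finitely many simply connected simple Lie groups of rank at least two remain. Each contains a dense Kazhdan subgroup, by the theorem of Margulis quoted as (3) in the Introduction. Form the direct product of $\widetilde G$ with these subgroups, and let $\Lambda$ be a finitely presented Kazhdan group that maps onto it.
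\end{proof}

In the other direction, the pigeonhole argument of \cite{FHU}, with the volume estimate used in \cite{Was,HRV}, bounds $\mu_\Lambda$ from above.

\begin{lem}\label{l:upper}
For every Kazhdan group $\Lambda$ there is $C$ such that $\mu_\Lambda(S)\le C^{\dim S}$ for all simple Lie groups $S$.
\end{lem}

\begin{proof}
Let $(F,\gep)$ be a Kazhdan pair. Each element of $\Ad(S)$ is $\exp(\ad X)$ with $\norm{\ad X}\le2\pi$, as one sees by conjugating into the fundamental alcove. The exponential is $1$-Lipschitz on skew-adjoint operators. A comparison of volumes therefore covers $\Ad(S)$ by $\kappa\le(1+16\pi/\gep)^{\dim S}$ sets of diameter at most $\gep/2$ in the operator norm.

Among more than $\kappa^{|F|}$ dense homomorphisms there are two, $\alpha$ and $\beta$, with $\norm{\Ad\alpha(g)-\Ad\beta(g)}\le\gep/2$ for all $g\in F$. Let $\Lambda$ act by \eqref{e:two} with $\rho_1=\Ad\circ\alpha$ and $\rho_2=\Ad\circ\beta$, and use the normalized Hilbert--Schmidt norm. The identity is a unit vector that $F$ moves by at most $\gep/2$. So there is a non-zero invariant operator, and $\alpha$ and $\beta$ are equivalent by Schur's lemma.
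\end{proof}

\begin{thm}\label{t:compact}
Let $H$ be a compact connected group. If $H$ has a dense Kazhdan subgroup, then $H$ maps neither onto the circle nor onto $SO(3)$, and $m_H$ grows at most exponentially. If $H$ has neither of these quotients and $m_H$ grows at most polynomially, then $H$ has a dense Kazhdan subgroup.
\end{thm}

\begin{proof}
Suppose that $H$ has a dense Kazhdan subgroup. The two quotients are excluded by (1) and (2) of the Introduction. The normal subgroups counted by $m_H$ are the kernels of pairwise inequivalent adjoint representations of $H$, which stay inequivalent on a dense subgroup. There are $O(d)$ simple Lie algebras of dimension at most $d$, so Lemma~\ref{l:upper} gives the exponential bound.

For the second assertion, let $\Lambda$ be as in Theorem~\ref{t:main}. We first observe that pairwise inequivalent dense homomorphisms $\alpha_i:\Lambda\to S_i$ combine to a dense homomorphism into $\prod_iS_i$. It suffices to check this for finitely many factors. The Lie algebra $\mathfrak h$ of the closure of the image is reductive and maps onto the Lie algebra of each $S_i$. The kernels of these maps are distinct, because the quotients are inequivalent $\Lambda$-modules. So the quotients correspond to distinct simple summands of $\mathfrak h$, and $\mathfrak h$ is the Lie algebra of the whole product.

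Since $H$ does not map onto the circle, it is a quotient, by a central subgroup, of a product $\prod_SS^{n_S}$ over the simply connected simple Lie groups \cite[Chapter 9]{HM}. Here $n_S\le m_H(\dim S)$ and $n_{SU(2)}=0$. By Theorem~\ref{t:main} and the polynomial bound, there is an integer $t\ge1$ with $n_S\le t\mu_\Lambda(S)$ for all $S$. The group $\Lambda^t$ has a dense homomorphism into $\prod_SS^{t\mu_\Lambda(S)}$, and this product maps onto $H$.
\end{proof}

\section{Questions}

\begin{question}\label{q:1}
Does the second assertion of Theorem~\ref{t:compact} hold whenever $m_H$ grows at most exponentially? In particular, does $\prod_{n\ge3}SU(n)^{2^{n^2}}$ contain a dense Kazhdan subgroup?
\end{question}

A positive answer would show that the bound $\exp(O(n^2))$ of \cite{Was,HRV} on the number of irreducible $n$-dimensional unitary representations of a Kazhdan group is sharp. This is the version for Kazhdan groups of a question of Wigderson; see \cite{P}.

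We made no attempt to optimize the constant in Theorem~\ref{t:ring}.

\begin{question}
What is the least $N\ge3$ such that $E_N(\Gamma)$ is Kazhdan for every Kazhdan group $\Gamma$?
\end{question}

\end{document}
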